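\documentclass[11pt]{article}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\V}{\mathbb V}\newcommand{\X}{\mathbb X}
\newcommand{\D}{\mathbf D}\newcommand{\K}{\mathbf K}\newcommand{\bG}{\mathbf\Gamma}
\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cU}{\mathcal U}
\newcommand{\cJ}{\mathcal J}\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
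\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\dist}{dist}

\title{Stochastic homogenisation of the $\phi^4_2$ model\\ in infinite volume, up to the critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $\phi^4_2$ measure associated with $\nabla\cdot A(x/\eps)\nabla$, where $A$ is symmetric, uniformly elliptic, H\"older continuous, and either periodic or random with finite range of dependence. We prove that its disorder-averaged two-point function lies between the two-point functions of the homogenised model with masses $m\pm\eps^\kappa$. These bounds have no prefactor. They hold in every volume, at all distances above $\eps^\kappa$, in both phases and at the critical point. It follows that the phase transition of the heterogeneous model occurs within $\eps^\kappa$ of the critical mass of the homogenised one. The main tool is a Harnack inequality for the derivatives of the two-point function with respect to the couplings.
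\end{abstract}

\tableofcontents

\section{Introduction}

For a constant positive definite matrix $\bar A$, the renormalised equation
\begin{equation}\label{e:spde}
\partial_t u=\nabla\cdot\bar A\nabla u-\lambda u^3-(m-\infty)u+\sqrt2\,\xi
\end{equation}
was solved in \cite{DD03}. It is the Langevin dynamic of the $\phi^4_2$ measure \cite{Sim74}. Hairer and Singh \cite{HS23} replaced $\bar A$ by a rapidly oscillating periodic field and proved convergence to the homogenised equation. Their counterterm has three parts: a divergent local function of the coefficients, a constant of order $\log(1/\eps)$, and a bounded constant. Chen and Xu \cite{CX23} treated time-independent periodic coefficients at the same time. More singular equations were homogenised in \cite{CFX24,CX24,HS25}, and renormalisation in the presence of random coefficients is studied in \cite{CS25}.

These homogenisation results concern a fixed bounded domain. They therefore do not see the main feature of the model, which is that in infinite volume it orders when $m$ drops below a critical value \cite{GJS75}. One would like to know whether a heterogeneous medium orders at the mass predicted by homogenisation, and whether the homogenised model describes its correlations at arbitrarily large distances. Convergence in finite volume does not decide this, since long range order is not stable under local limits. A random medium adds a second difficulty: an infinite sample contains arbitrarily large regions in which homogenisation fails.

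In this article we answer both questions for the equilibrium measure, in periodic and in random media. Theorem~\ref{t:main} states that the averaged two-point function satisfies
\[
\bar G_{m+\eps^\kappa}(x,y)\le\E\,G^\eps_m(x,y)\le\bar G_{m-\eps^\kappa}(x,y),\qquad |x-y|\ge\eps^\kappa,
\]
uniformly in the volume, where $\bar G$ belongs to the homogenised model. Thus the whole effect of the microstructure is bounded by a small change of mass. Theorem~\ref{t:crit} deduces the location of the phase transition. As in \cite{HS23}, the counterterm is a function of the medium at scale $\eps$ plus a deterministic constant. The finite part of that constant is what fixes the critical point.

The strategy goes back to Aizenman and Grimmett \cite{AG91}: along a path of models, one bounds the derivative of a correlation function by its derivative in a reference parameter, here the mass. The usual proofs of such bounds modify configurations locally, at a cost which blows up in the continuum limit. We use instead the monotonicity of Ursell functions, due to Camia, Jiang and Newman \cite{CJN23,CJN26}. It turns the Schwinger--Dyson equation into a Harnack inequality which loses only powers of the logarithm of the cutoff. As in Nelson's stability argument, such a loss is beaten by any polynomial rate of convergence. Comparisons between random and pure ferromagnets at a fixed lattice spacing go back at least to \cite{ACCN87}.

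\paragraph{Outline of the article.}
The proof has three steps.
\begin{enumerate}
\item We move the interaction onto a sparse grid, at the price of a small change of mass. After this, the medium enters only through its Green's function on that grid.
\item We compare two media whose Green's functions are close everywhere.
\item We show that, on average, repairing the rare regions where they are not close also costs only a small change of mass.
\end{enumerate}
The rest of this section fixes notation, recalls known results and states the main theorems. Section~\ref{s:ker} contains the linear homogenisation estimates and Section~\ref{s:har} the Harnack inequality. The three steps are carried out in Section~\ref{s:comp} and combined in Section~\ref{s:proof}. Appendix~\ref{a:lat} checks that the lattice approximation converges in finite volume.

\subsection{The measures}

Fix $\lambda>0$, $\Lambda\ge1$ and $\theta\in(0,1)$. We work on $\T=\R^2/L\Z^2$ with $L\in\N$, and always take $1/\eps\in\N$. A \emph{unit square} is a set $\square=k+[0,1)^2$ with $k\in\Z^2$. Constants $c,C>0$ may change from line to line and, outside the appendix, do not depend on $L$.

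A \emph{medium} is a measurable field $A$ of symmetric matrices with eigenvalues in $[\Lambda^{-1},\Lambda]$. It is \emph{$\eps$-regular} if $|A(x)-A(y)|\le C(|x-y|/\eps)^\theta$. We write $\Gamma_M=(M^2-\nabla\cdot A\nabla)^{-1}$, both for the operator and for its kernel, and $\Gamma=\Gamma_1$. For a regular medium and a bounded function $m$, set
\begin{equation}\label{e:nu}
\nu[A,m](d\phi)\propto\exp\Big(-\int_\T\frac\lambda4\wick{\phi^4}+\frac{m(x)-1}2\wick{\phi^2}\,dx\Big)\,\mathcal N(0,\Gamma)(d\phi),
\end{equation}
with Wick ordering relative to $\Gamma$. Its covariance is denoted by $G[A,m]$. We shall see that it is a locally bounded function off the diagonal. Inequalities between such functions are meant almost everywhere.

\subsection{Lattice models}

By \cite{MW53}, there are a finite set $\mathbf E\subset\Z^2\setminus\{0\}$ containing the two basis vectors, a constant $\Lambda_1$, and Lipschitz functions $\omega_e$ with values in $[2/\Lambda_1,\Lambda_1/2]$, such that $A=\sum_{e\in\mathbf E}\omega_e(A)\,e\otimes e$ for every symmetric matrix with eigenvalues in $[\Lambda^{-1},\Lambda]$.

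A \emph{lattice model} $\cM$ consists of a spacing $\delta$ with $1/\delta\in\N$, conductances $\omega_e(x)\in[\Lambda_1^{-1},\Lambda_1]$ for $x\in\V=\delta\Z^2/L\Z^2$ and $e\in\mathbf E$, and a bounded mass $m\colon\T\to\R$. Functions on $\V$ are identified with functions on $\T$ which are constant on the cells $x+[0,\delta)^2$. Let
\[
\cE(\phi)=\sum_{x\in\V}\sum_{e\in\mathbf E}\omega_e(x)(\phi_{x+\delta e}-\phi_x)^2,
\]
and let $\Gamma_M(x,y)$ be the covariance of the Gaussian field with quadratic form $\cE(\phi)+M^2\int\phi^2$. We also view $\Gamma_M$ as an integral operator on $L^2(\T)$. The Hamiltonian of $\cM$ is
\[
\frac12\cE(\phi)+\int_\T\Big(\frac\lambda4\phi_x^4+\frac{m(x)-3\lambda\Gamma(x,x)}2\phi_x^2\Big)dx .
\]
Its two-point function is $G$, and $G_{\pm\vartheta}$ is the two-point function for the mass $m\pm\vartheta$. The \emph{discretisation} of $(A,m)$ is the model with $\omega_e(x)=\omega_e(A(x))$. For two models, possibly with different spacings, put
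\[
d(\cM,\cM')=\|\Gamma-\Gamma'\|_{L^2\to L^2}+\sup_B\Big|\int_B(m-m')\Big|,
\]
where $B$ ranges over the axis-parallel rectangles contained in a unit square.

The following bounds are obtained by integrating the Gaussian and H\"older estimates on heat kernels against $e^{-M^2t}$ and summing over periods, see \cite{Del99} for the lattice and \cite{Aro67} for the continuum.

\begin{lemma}\label{l:green}
There is $\alpha\in(0,1)$ such that, for every lattice model, $1\le M\le1/\delta$ and $|x-x'|\le1/M$,
\begin{gather}
0\le\Gamma_M(x,y)\le C\log(2/\delta)\,e^{-cM|x-y|},\qquad\Gamma_M(x,x')\ge c,\label{e:g1}\\
|\Gamma_M(x,y)-\Gamma_M(x',y)|\le C\log(2/\delta)\Big(1\wedge\frac{|x-x'|+\delta}{|x-y|}\Big)^{\alpha}e^{-cM|x-y|}.\label{e:g2}
\end{gather}
For every medium and $M\ge1$, one has $\Gamma_M(x,y)\le Ce^{-cM|x-y|}$ if $M|x-y|\ge1$, as well as
\begin{equation}\label{e:g3}
\|\Gamma_M(x,\cdot)\|_{L^2}\le C/M,\qquad\|\Gamma(x,\cdot)-\Gamma(x',\cdot)\|_{L^2}\le C|x-x'|^\alpha .
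\end{equation}
\end{lemma}

\subsection{Stochastic homogenisation}

\begin{assumption}\label{ass}
$A$ is a random medium on $\R^2$ with $|A(x)-A(y)|\le\Lambda|x-y|^\theta$. Its law is invariant under translations by $\Z^2$, and its restrictions to two sets at distance at least $1$ are independent.
\end{assumption}

Deterministic periodic fields satisfy this assumption. Let $\bar A$ be the homogenised matrix. For a unit square $\square$ and $i=1,2$, let $\Phi_i\in H^1_0(\square)$ be the function for which
\[
\mathbf g_i=A(\cdot/\eps)(e_i+\nabla\Phi_i)-\bar Ae_i
\]
is divergence free in $\square$. We need one result from the quantitative theory, namely the error estimate for the Dirichlet problem with affine data \cite[Ch.~2]{AKM19}.

\begin{theorem}\label{t:akm}
There is $\beta_0\in(0,1)$ such that for small $\eps$, with probability at least $1-\exp(-\eps^{-\beta_0})$,
\begin{equation}\label{e:good}
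\|\Phi_i\|_{L^2(\square)}+\|\mathbf g_i\|_{H^{-1}(\square)}\le\eps^{\beta_0},\qquad i=1,2.
\end{equation}
\end{theorem}

We call $\square$ \emph{good} if \eqref{e:good} holds and \emph{bad} otherwise. To obtain a regular medium on $\T$, we set $A_\eps=\bar A+\chi\,(A(\cdot/\eps)-\bar A)$ on $[0,L)^2$, where $\chi=1\wedge\eps^{-1}\dist(\cdot,\partial[0,L]^2)$.

\subsection{Main results}

For the medium $A_\eps$, the kernel $\Gamma-\Gamma_{1/\eps}$ is continuous, and we define
\[
F_\eps(x)=(\Gamma-\Gamma_{1/\eps})(x,x),\qquad\mathfrak c_\eps=\E\fint_\T F_\eps,\qquad V_\eps=3\lambda(F_\eps-\mathfrak c_\eps).
\]
The two objects to be compared are
\[
G^\eps_m=G[A_\eps,m+V_\eps]\qquad\text{and}\qquad\bar G_m=G[\bar A,m],\qquad m\in\R.
\]
The counterterm in $G^\eps_m$ is thus $3\lambda(\Gamma_{1/\eps}(x,x)+\mathfrak c_\eps)$. The first summand is divergent and depends on the medium only at distance $O(\eps)$ from $x$, up to exponential tails. The second is a deterministic constant.

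\begin{theorem}\label{t:main}
Under Assumption~\ref{ass} there are $\kappa,\eps_0>0$ such that, for all $\eps\le\eps_0$, all $L\in\N$ and all $|m|\le\log^2(1/\eps)$,
\[
\bar G_{m+\eps^\kappa}(x,y)\le\E\,G^\eps_m(x,y)\le\bar G_{m-\eps^\kappa}(x,y)\qquad\text{whenever }|x-y|\ge\eps^\kappa.
\]
\end{theorem}

Call a family of two-point functions indexed by $L$ \emph{disordered} if there are $c,C>0$ such that, for all large $L$, it is bounded by $Ce^{-c|x-y|}$ on $\{|x-y|\ge1\}$. Call it \emph{ordered} if there is $c>0$ such that, for each $n$ and all large $L$, it is at least $c$ on $\{1\le|x-y|\le n\}$.

\begin{theorem}\label{t:crit}
There is a universal constant $\mathfrak m\in\R$ with the following property. Set
\begin{equation}\label{e:mc}
\bar\lambda=\frac\lambda{\sqrt{\det\bar A}},\qquad m_c=\bar\lambda\Big(\mathfrak m+\frac3{4\pi}\log\bar\lambda\Big).
\end{equation}
Then $\bar G_m$ is disordered for $m>m_c$ and ordered for $m<m_c$. Under Assumption~\ref{ass} and for small $\eps$, the function $\E\,G^\eps_m$ is disordered for $m>m_c+\eps^\kappa$ and ordered for $m<m_c-\eps^\kappa$.
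\end{theorem}

\begin{remark}
By Theorem~\ref{t:main}, the correlation length and the long range order parameter of $\E\,G^\eps_m$ lie between those of the homogenised model at the masses $m\pm\eps^\kappa$. The same proof applies with $V_\eps=0$, that is, with plain Wick ordering. If $A$ is periodic, there is no expectation and the cutoff $\chi$ can be omitted. One may then take for $V_\eps$ any $\eps$-periodic function of mean zero bounded by $C\log(1/\eps)$, which is the kind of remainder left by the counterterms of \cite{HS23}.
\end{remark}

\begin{remark}
Unlike \cite{HS23}, we need $A$ to be symmetric and independent of time, because we work with the Gibbs measure. We do not try to optimise $\kappa$, and we do not determine the phase for $|m-m_c|\le\eps^\kappa$.
\end{remark}

Both theorems are derived from the following comparison principle, which does not refer to homogenisation. We write $\cM_\square$ for the conductances and the mass of $\cM$ in $\square$.

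\begin{theorem}\label{t:comp}
There is $\kappa>0$ such that the following holds for every $N\ge1$, all $\eta\le\eta_0(N)$ and all $L$. Let $\ell=\log(1/\eta)$, and let $\cM,\cM'$ be lattice models with spacings in $[\eta^N,\eta]$ and masses bounded by $N\ell^2$.
\begin{enumerate}
\item If $d(\cM,\cM')\le\eta$, then
\begin{equation}\label{e:sand}
G'_{+\eta^\kappa}\le G\le G'_{-\eta^\kappa}\qquad\text{on }\{|x-y|\ge\eta^\kappa\}.
\end{equation}
\item Suppose instead that $\cM,\cM'$ are random, with the same deterministic spacing. Suppose that for every $\square$ one has $\PP(\cM_\square\ne\cM'_\square)\le e^{-1/\eta}$, and that $(\cM_\square,\cM'_\square)$ is independent of the collection of all such pairs for squares at distance greater than $N\ell^2$ from $\square$. Then \eqref{e:sand} holds for $\E G$ and $\E G'$.
\end{enumerate}
\end{theorem}

The hypotheses are symmetric in $\cM$ and $\cM'$. Up to increasing $N$, they are also unchanged when a bounded constant is added to both masses. It is therefore enough to prove the upper bounds, and successive comparisons can be chained.

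\section{Homogenisation Estimates for Kernels}\label{s:ker}

In this section $\|\cdot\|$ is the $L^2$ norm or the associated operator norm, and $\ell_\eps=\log(1/\eps)$.

\begin{lemma}\label{l:disc}
Let $A$ be $\eps$-regular and let $\Gamma^\delta$ be the Green's function of its discretisation with spacing $\delta\le\eps$. Then $\|\Gamma^\delta-\Gamma\|\le C(\delta/\eps)^\theta$.
\end{lemma}

\begin{proof}
Put $\varsigma=(\delta/\eps)^\theta$, $u=\Gamma f$ and $v=\Gamma^\delta f'$ with $\|f\|=\|f'\|=1$. Let $\tau_h$ be the translation by $h$, where $|h|\le C\delta$. Then
\[
(1-\nabla\cdot A\nabla)(\tau_hu-u)=\nabla\cdot\big((\tau_hA-A)\nabla\tau_hu\big)+\tau_hf-f,
\]
so the energy estimate gives $\|\tau_h\nabla u-\nabla u\|\le C\varsigma$. The same argument gives this bound for the difference quotients $\nabla^\delta_ev$ when $h\in\delta\Z^2$.

Let $\bar u$ be the cell average of $u$ and $\tilde v$ the bilinear interpolation of $v$. They are within $C\delta$ of $u$ and $v$ in $L^2$. By the translation bounds, $\nabla_e^\delta\bar u-e\cdot\nabla u$ and $\nabla^\delta_ev-e\cdot\nabla\tilde v$ have norm at most $C\varsigma$. Hence the right hand sides of
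\[
\int\bar uf'=\cE(\bar u,v)+\int\bar uv,\qquad\int f\tilde v=\int\nabla u\cdot A\nabla\tilde v+\int u\tilde v
\]
differ by at most $C\varsigma$. This shows that $|\int uf'-\int fv|\le C\varsigma$.
\end{proof}

Define the \emph{repaired medium} $\hat A$ to be $A_\eps$ on good squares. On a bad square $\square$, set $\hat A=A_\eps+\chi_\square(\bar A-A_\eps)$ with $\chi_\square=1\wedge\eps^{-1}\dist(\cdot,\partial\square)$. This medium is $\eps$-regular. Let $\hat\Gamma$ and $\bar\Gamma$ be the Green's functions of $\hat A$ and $\bar A$.

\begin{prop}\label{p:hom}
For every realisation of $A$ one has $\|\hat\Gamma-\bar\Gamma\|\le C\eps^{\beta_0/8}$.
\end{prop}

\begin{proof}
This is the usual two-scale expansion. Let $\|f\|=1$, $\bar u=\bar\Gamma f$ and $h=\eps^{\beta_0/4}$. Obtain $\psi$ by mollifying $\nabla\bar u$ at scale $h$ and multiplying by a smooth cutoff, which vanishes within distance $h$ of the sides of the unit squares and equals $1$ at distance $2h$. Since $\|\bar u\|_{H^2}\le C$, the trace inequality and the standard bounds on mollifiers give
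\[
\|\nabla\bar u-\psi\|\le Ch^{1/2},\qquad\sum_\square\|\psi\|^2_{W^{2,\infty}(\square)}\le Ch^{-6}.
\]
Redefine $\Phi_i$ and $\mathbf g_i$ to be zero on bad squares, and let $w=\bar u+\sum_i\Phi_i\psi_i$. On the support of $\psi$, the medium $\hat A$ equals $A(\cdot/\eps)$ in good squares and $\bar A$ in bad ones. Therefore
\[
\hat A\nabla w-\bar A\nabla\bar u=(\hat A-\bar A)(\nabla\bar u-\psi)+\sum_i\Phi_i\hat A\nabla\psi_i+\sum_i\psi_i\mathbf g_i .
\]
By \eqref{e:good}, the first two terms and $w-\bar u$ have norm at most $C(h^{1/2}+\eps^{\beta_0}h^{-3})$. For the last term and $v\in H^1$, we use that $\mathbf g_i$ is divergence free in each square:
\[
\Big|\int\psi_i\,\mathbf g_i\cdot\nabla v\Big|=\Big|\int v\,\nabla\psi_i\cdot\mathbf g_i\Big|\le C\eps^{\beta_0}h^{-3}\|v\|_{H^1}.
\]
Thus $(1-\nabla\cdot\hat A\nabla)w-f$ has $H^{-1}$ norm at most $C\eps^{\beta_0/8}$, and the energy estimate concludes the proof.
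\end{proof}

\begin{lemma}\label{l:V}
There is $\beta>0$ such that, for small $\eps$, there is a random function $\tilde V$ with $|\tilde V|\le C\ell_\eps$ and $|\tilde V-V_\eps|\le\eps$, for which $\tilde V(x)$ depends only on $A_\eps$ within distance $\ell_\eps^2$ of $x$, and
\[
\PP\Big(\sup_{B\subset\square}\Big|\int_B\tilde V\Big|>\eps^\beta\Big)\le\exp(-\eps^{-\beta})\qquad\text{for every }\square .
\]
\end{lemma}

\begin{proof}
For a medium and $1\le M\le M'\le1/\eps$, let
\[
F_{M,M'}(x)=(\Gamma_M-\Gamma_{M'})(x,x)=\int_{M^2}^{M'^2}\|\Gamma_{\sqrt z}(x,\cdot)\|^2\,dz.
\]
By \eqref{e:g3} this lies in $[0,C\ell_\eps]$. If two media agree on the ball $B(x,\rho)$, the difference of their functions $\Gamma_M(\cdot,x)$ solves the homogeneous equation in that ball. By the maximum principle and Lemma~\ref{l:green}, their values of $F_{M,M'}(x)$ differ by at most $Ce^{-cM\rho}$ when $M\rho\ge1$. Write $F^\rho_{M,M'}(x)$ for the value in the medium which equals $A_\eps$ on $B(x,\rho)$ and $\bar A$ elsewhere. Then $\tilde V=3\lambda(F^{\rho}_{1,1/\eps}-\mathfrak c_\eps)$ with $\rho=\ell_\eps^2$ has the required bounds and locality.

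For the probability estimate, let $M=\eps^{-\gamma}$ with $\gamma>0$ small and split $F_\eps=F_{1,M}+F_{M,1/\eps}$. By the resolvent identity,
\[
F_{1,M}(x)=(M^2-1)\big(\Gamma(x,\cdot),(1+(M^2-1)\Gamma)^{-1}\Gamma(x,\cdot)\big)_{L^2}.
\]
Averaging $x$ over a ball of radius $h$ and using \eqref{e:g3} gives $\|\hat\Gamma(x,\cdot)-\bar\Gamma(x,\cdot)\|\le C(h^\alpha+h^{-1}\|\hat\Gamma-\bar\Gamma\|)$. By Proposition~\ref{p:hom}, the functions $F_{1,M}$ of $\hat A$ and $\bar A$ therefore differ by at most $CM^4\eps^{\beta_1}$ for some $\beta_1>0$. This is at most $1/M$ if $\gamma$ is small, and the function for $\bar A$ is constant. If all squares within distance $\ell_\eps^2$ of $\square$ are good, locality shows that the function $F_{1,M}$ of $A_\eps$ is within $2/M$ of this constant on $\square$. This event fails with probability at most $C\ell_\eps^4\exp(-\eps^{-\beta_0})$.

The second summand is within $Ce^{-c\sqrt M}$ of $F'=F^{\rho}_{M,1/\eps}$, where now $\rho=M^{-1/2}$. The field $F'$ has range of dependence $3\rho$. Cut $B$ into at most $CM$ cells of side at most $3\rho$, and sort these into a bounded number of classes of independent cells. Hoeffding's inequality gives
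\[
\PP\Big(\Big|\int_B(F'-\E F')\Big|>M^{-1/4}\Big)\le C\exp(-c\sqrt M/\ell_\eps^2).
\]
Moreover, $\E F'$ is $\eps\Z^2$-periodic outside the $2\rho$-neighbourhood of $\partial[0,L]^2$.

Take a union bound over rectangles with corners in $\eps\Z^2$. We find a constant $c_*$, independent of $\square$, such that $|\int_B(F_\eps-c_*)|\le M^{-1/5}$ for all $B\subset\square$, with probability at least $1-\exp(-M^{1/3})$. Taking expectations with $B=\square$ shows that $|\mathfrak c_\eps-c_*|\le2M^{-1/5}$. The claim follows with $\beta=\gamma/6$.
\end{proof}

\section{A Harnack Inequality}\label{s:har}

\subsection{Correlation inequalities}

A \emph{ferromagnet} is a probability measure on $\R^\X$, with $\X$ finite, having all moments and a density proportional to $e^{-H}$, where
\[
H(\phi)=\sum_p(\lambda_p\phi_p^4+w_p\phi_p^2)-\sum_{p\ne q}J_{pq}\phi_p\phi_q,\qquad\lambda_p\ge0,\quad J_{pq}\ge0.
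\]
Its moments are limits of moments of ferromagnetic Ising models, in which each $\phi_p$ is a positive combination of spins \cite{SG73}. Sites with $\lambda_p=0$ are included by letting $\lambda_p\downarrow0$. We use the inequalities of Griffiths and Lebowitz freely, see \cite{FFS92}. In particular, $G(p,q)=\av{\phi_p\phi_q}$ is increasing in $J$ and decreasing in $w$.

Fix $a,b\in\X$ and write
\[
\D(P)=\av{\phi_a\phi_bP}-\av{\phi_a\phi_b}\av P,\qquad u(p,q)=\D(\phi_p\phi_q).
\]
Then $\D(P)\ge0$ for every monomial $P$. The quantity $\D(P)$ has two interpretations. It is the derivative of $G(a,b)$ when a multiple of $P$ is subtracted from $H$, and it is the derivative of $\av P$ in the coupling between $a$ and $b$. Integration by parts gives, for polynomials $P$,
\begin{equation}\label{e:ibp}
\av{P\,\partial_pH}=\av{\partial_pP},\qquad\D(P\,\partial_pH)=\D(\partial_pP)+\one_{p=a}\av{\phi_bP}+\one_{p=b}\av{\phi_aP}.
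\end{equation}

The next result is \cite[Thm~1]{CJN23}. Its proof was corrected in \cite{CJN26}, and the statement is unchanged.

\begin{theorem}\label{t:cjn}
In a finite Ising model with ferromagnetic pair couplings and no external field, the joint cumulant of any $2k$ spins, not necessarily distinct, multiplied by $(-1)^{k-1}$, is non-decreasing in each coupling.
\end{theorem}

\begin{lemma}\label{l:mom}
For a ferromagnet and $X=\sum_pf_p\phi_p$ with $f\ge0$,
\begin{gather}
\D(\phi_p^3\phi_q)\le3G(p,p)u(p,q)+3G(p,q)u(p,p),\label{e:m1}\\
\D(X^4)\le6\av{X^2}\D(X^2),\qquad\D(X^6)\le765\av{X^2}^2\D(X^2).\label{e:m2}
\end{gather}
\end{lemma}

\begin{proof}
It suffices to treat Ising models. There $\D$ is a positive combination of derivatives in the couplings, and we let it act on functions of moments by the chain rule. The case $k=2$ of Theorem~\ref{t:cjn} gives \eqref{e:m1} and the first bound in \eqref{e:m2}.

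For the last bound we use the random cluster representation \cite{Gri06}. Conditionally on the clusters, $X=\sum_i\pm f_i$ with independent signs, where $f_i\ge0$ is the total weight of the $i$th cluster. The conditional expectation of $\cos(yX)+y^2X^2/2$ is $\prod_i\cos(yf_i)+\frac{y^2}2\sum_if_i^2$. Merging clusters $i$ and $j$ changes it by
\[
y^2f_if_j-\sin(yf_i)\sin(yf_j)\prod_{k\ne i,j}\cos(yf_k)\ge0 .
\]
The random cluster measure is stochastically increasing in the couplings, so $-\D(\cos yX)\le\frac{y^2}2\D(X^2)$.

Let $\kappa_n$ be the cumulants of $X$. Differentiating $-\log\av{\cos yX}$ gives
\[
\frac{-\D(\cos yX)}{\av{\cos yX}}=\sum_{k\ge1}(-1)^{k-1}\D\kappa_{2k}\,\frac{y^{2k}}{(2k)!},
\]
and all coefficients are non-negative by Theorem~\ref{t:cjn}. For $0\le y\le y_0=\kappa_2^{-1/2}$ the denominator is at least $1/2$. By Pringsheim's theorem the series converges at $y_0$, where its sum is at most $y_0^2\D\kappa_2$. Hence $\D\kappa_6\le720\kappa_2^2\D\kappa_2$. Finally, $\av{X^6}=\kappa_6+15\kappa_4\kappa_2+15\kappa_2^3$, while $\kappa_4\le0$ and $\D\kappa_4\le0$.
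\end{proof}

\subsection{Extended models}

From now until the end of Section~\ref{s:comp}, $\eta$, $\ell$ and $N$ are as in Theorem~\ref{t:comp} and $\eta$ is small. We write $X\lesssim Y$ for $X\le\ell^CY$, with $C$ independent of $\eta$ and $L$.

Let $r=1/\lceil\eta^{-\alpha/60}\rceil$ and $S=r\Z^2/L\Z^2$. We attach to each $s\in S$ a new vertex $s^*$, located at $s$, by an edge of resistance $\varrho_s\in[1,C\ell]$. For $x\in B_s=s+[0,r)^2$ we write $x^*=s^*$. On $\X=\V\sqcup S^*$ define the matrix $\K_M$ by
\[
\phi\cdot\K_M\phi=\cE(\phi)+M^2\int\phi^2+\sum_{s\in S}\frac{(\phi_{s^*}-\phi_s)^2}{\varrho_s}.
\]
Its inverse is $\bG_M(p,q)=\Gamma_M(p,q)+\sum_s\varrho_s\one_{p=q=s^*}$. We drop the index $M$ when it equals $1$. For $t\in[0,1]$, let $\mu=\mu^t$ give weight $(1-t)\delta^2$ to each point of $\V$ and $tr^2$ to each point of $S^*$. We identify $\mu$ with a diagonal matrix. By \eqref{e:g1}, for $1\le M\le1/r$,
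\begin{equation}\label{e:kato}
\bG_M\le C\ell,\qquad\sum_q\bG_M(p,q)\mu_q\le C\ell M^{-2}.
\end{equation}
An \emph{extended model} is a ferromagnet with Hamiltonian
\begin{equation}\label{e:ext}
H=\frac12\phi\cdot\K\phi+\sum_p\mu_p\Big(\frac\lambda4\phi_p^4+\frac{w_p}2\phi_p^2\Big)-\frac12\phi\cdot\cJ\phi,
\end{equation}
where $|w_p|\le\ell^3$, and $\cJ$ is symmetric with non-negative entries and $\sum_q\cJ_{pq}\le r\mu_p$. Put
\[
\cU=\sum_p\mu_pu(p,p).
\]
When a constant $\vartheta$ is subtracted from $w$, the derivative of $G(a,b)$ in $\vartheta$ is $\cU/2$. Our aim is to bound other derivatives by $\cU$.

\begin{lemma}\label{l:var}
In an extended model, $\mathsf v=\max_pG(p,p)\lesssim1$.
\end{lemma}

\begin{proof}
By \eqref{e:ibp},
\begin{equation}\label{e:sd}
(\K G)(p,q)=\one_{p=q}-\mu_p\big(\lambda\av{\phi_p^3\phi_q}+w_pG(p,q)\big)+(\cJ G)(p,q).
\end{equation}
We have $\av{\phi_p^3\phi_q}\ge G(p,p)G(p,q)$ and $G(p,q)\le\sqrt{G(p,p)\mathsf v}$. The second term on the right is therefore non-positive unless $\lambda G(p,p)\le\ell^3$, and it is always at most $C\mu_p\ell^{9/2}\sqrt{\mathsf v}$. The third is at most $r\mu_p\mathsf v$. Applying $\bG$ and using \eqref{e:kato} gives $\mathsf v\le C\ell(1+\ell^{9/2}\sqrt{\mathsf v}+r\mathsf v)$, which implies the claim.
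\end{proof}

\begin{prop}\label{p:har}
There is $R=\ell^C$ with the following property. For every extended model and all $a,b\in\X$, there is a function $W\ge0$ on $\T$ with
\begin{equation}\label{e:W}
W(x)\le e^{R|x-y|}W(y),\qquad\sup W+\int W+r^2\sum_{s\in S}W(s)\lesssim\cU,
\end{equation}
such that, for all $p,q\in\X$,
\begin{gather}
u(p,q)\lesssim e^{R|p-q|}W(p),\qquad G(b,q)\lesssim e^{R|a-q|}\,\cU,\label{e:har}\\
G(p,b)\lesssim e^{R|p-q|}G(q,b),\qquad e^{-R|p-q|}\lesssim G(p,q).\label{e:harG}
\end{gather}
\end{prop}

\begin{proof}
Choose $k=\ell^C\ge\ell^3+3\lambda\mathsf v$, and set $\mathbf B=\K+k\mu$ and $g=\mathbf B^{-1}$. The matrix $\mathbf B$ has non-positive off-diagonal entries and satisfies the minimum principle. Hence any $h$ with $\mathbf Bh\ge0$ is non-negative and satisfies
\begin{equation}\label{e:min}
h(q)\ge\frac{g(q,p)}{g(p,p)}\,h(p).
\end{equation}
Indeed, the difference of the two sides vanishes at $q=p$ and is a supersolution elsewhere.

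By the resolvent identity and \eqref{e:kato}, we have the entrywise bounds
\[
g\ge(\K_M+k\mu)^{-1}\ge\bG_M-k\,\bG_M\mu\,\bG_M\ge\bG_M-Ck\ell^2M^{-2}.
\]
Take $M^2=k\ell^3$. Then \eqref{e:g1} gives $g(p,q)\ge c$ for $|p-q|\le1/M$. Now apply \eqref{e:min} to the columns of $g$ along a chain of at most $2M|p-q|+1$ such steps, using $g\le C\ell$. For a suitable $R=\ell^C$, this gives
\begin{equation}\label{e:pot}
g(p,q)\ge ce^{-R|p-q|},\qquad\text{and hence}\qquad h(p)\lesssim e^{R|p-q|}h(q)\quad\text{if }\mathbf Bh\ge0.
\end{equation}
By \eqref{e:sd} and Lebowitz's inequality, $\mathbf BG(\cdot,q)\ge\one_q$. This proves \eqref{e:harG}.

Next, \eqref{e:ibp} with $P=\phi_q$ and \eqref{e:m1} give
\[
(\mathbf Bu(\cdot,q))(p)+k\mu_pu(p,p)\ge\one_{p=a}G(b,q).
\]
Let $v(p)=k\sum_zg(p,z)\mu_zu(z,z)$. Then \eqref{e:pot} applies to $u(\cdot,q)+v$ for each $q$, and $cG(b,q)\le u(a,q)+v(a)$. We use \eqref{e:pot} once in each argument of the symmetric function $u$. For every $z$, this yields
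\begin{equation}\label{e:two}
u(p,q)+v(p)\lesssim e^{R|p-z|}\big(u(z,q)+v(z)\big)\lesssim e^{R|p-z|+R|q-z|}\big(u(z,z)+v(z)\big).
\end{equation}
Define
\[
W(x)=\sum_ze^{-R|x-z|}\big(u(z,z)+v(z)\big)\mu_z .
\]
Since $\K\one\ge0$, we have $k\sum_pg(z,p)\mu_p\le1$, so that $\sum_p\mu_pv(p)\le\cU$. This gives \eqref{e:W}. Finally, multiply \eqref{e:two} by $e^{-3R|p-z|}\mu_z$ and sum over $z$. Because $\sum_ze^{-3R|p-z|}\mu_z\ge cR^{-2}$, we get $u(p,q)+v(p)\lesssim e^{R|p-q|}W(p)$. This implies both bounds in \eqref{e:har}.
\end{proof}

\section{Comparison of Lattice Models}\label{s:comp}

Throughout this section $\vartheta=r^{\alpha/4}$.

\subsection{Moving the interaction}

Given a lattice model $\cM$ and resistances $\varrho$, consider the extended models
\[
H^t=\frac12\phi\cdot\K\phi+\int_\T\big((1-t)U_x(\phi_x)+tU_x(\phi_{x^*})\big)dx,\qquad U_x(\phi_p)=\frac\lambda4\wick{\phi_p^4}+\frac{m(x)-1}2\phi_p^2,
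\]
with Wick ordering relative to $\bG$. For $t=0$ the marginal on $\V$ is $\cM$. For $t=1$ the interaction lives on $S^*$. We call the latter the \emph{sparse model}, and write $G^*(a,b)=\av{\phi_{a^*}\phi_{b^*}}$ for its two-point function.

\begin{prop}\label{p:sparse}
If $a,b\in\T$ and $|a-b|\ge2\sqrt r$, then $G^*_{+2\vartheta}(a,b)\le G(a,b)\le G^*_{-2\vartheta}(a,b)$.
\end{prop}

\begin{proof}
Choose $M\lesssim1$ so large that $cM\ge2R$ in Lemma~\ref{l:green}, and let $\bar\mu=\mu^0+\mu^1$. For $x\in\T$, set
\[
Z=\phi_{x^*}-\phi_x,\qquad\zeta_p(x)=\bG_M(x^*,p)-\bG_M(x,p).
\]
By \eqref{e:g2}, $|\zeta_p(x)|\lesssim(1\wedge r/|x-p|)^\alpha e^{-2R|x-p|}$, so that
\begin{equation}\label{e:zeta}
\sum_p|\zeta_p(x)|e^{R|x-p|}\bar\mu_p\lesssim r^\alpha,\qquad\int|\zeta_p(x)|e^{R|x-p|}dx\lesssim r^\alpha .
\end{equation}
Write $H^t=\frac12\phi\cdot\K_M\phi+\mathcal V$. Then $\partial_p\mathcal V$ is a combination of $\phi_p$ and $\phi_p^3$ with coefficients $\lesssim\bar\mu_p$ in absolute value, and
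\begin{equation}\label{e:Z}
Z=\sum_p\zeta_p\,(\partial_pH^t-\partial_p\mathcal V).
\end{equation}

\emph{Step 1: from $t=0$ to $t=1$.} Let $G^t$ be the two-point function of $H^t$. We claim that
\begin{equation}\label{e:dt}
|\partial_tG^t(a,b)|=\Big|\int\D\big(U_x(\phi_{x^*})-U_x(\phi_x)\big)dx\Big|\lesssim r^\alpha\cU .
\end{equation}
Denote Wick ordering relative to $\bG_M$ by a subscript $M$. Let $n\in\{2,4\}$, $X_\tau=\phi_x+\tau Z$ for $\tau\in[0,1]$, and $P=\wick{X_\tau^{n-1}}_M$. Differentiating the Hermite polynomial in both its argument and its variance gives
\[
\partial_\tau\wick{X^n_\tau}_M=n\Big(ZP-\sum_p\zeta_p\partial_pP\Big).
\]
By \eqref{e:Z} and \eqref{e:ibp}, it follows that
\[
\frac1n\partial_\tau\D(\wick{X_\tau^n}_M)=\zeta_a\av{\phi_bP}+\zeta_b\av{\phi_aP}-\sum_p\zeta_p\D(P\,\partial_p\mathcal V).
\]
The product $P\,\partial_p\mathcal V$ is a combination of monomials of degree $j\in\{2,4,6\}$ in $\phi_x,\phi_{x^*},\phi_p$. Each of them occurs in $(\phi_x+\phi_{x^*}+\phi_p)^j$, and $\D$ is non-negative on monomials. By \eqref{e:m2}, Lemma~\ref{l:var} and Proposition~\ref{p:har}, we get
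\[
|\D(P\,\partial_p\mathcal V)|\lesssim\bar\mu_p\,\D\big((\phi_x+\phi_{x^*}+\phi_p)^2\big)\lesssim\bar\mu_pe^{R|x-p|}W(x).
\]
Lebowitz's inequality and \eqref{e:har} give $|\av{\phi_bP}|\lesssim\av{\phi_bX_\tau}\lesssim e^{R|a-x|}\cU$. The same holds with $a$ and $b$ exchanged. Integrating in $\tau$ and $x$, and using \eqref{e:zeta} and \eqref{e:W}, we obtain
\begin{equation}\label{e:wick}
\int\big|\D\big(\wick{\phi_{x^*}^n}_M-\wick{\phi_x^n}_M\big)\big|\,dx\lesssim r^\alpha\cU .
\end{equation}
Up to an additive constant,
\[
U_x(\phi_p)=\frac\lambda4\wick{\phi_p^4}_M+\frac{m(x)-1-3\lambda f(p)}2\wick{\phi_p^2}_M,\qquad f(p)=(M^2-1)\int\Gamma(p,z)\Gamma_M(z,p)\,dz .
\]
Lemma~\ref{l:green} gives $|f|\lesssim1$ and $|f(x^*)-f(x)|\lesssim r^\alpha$, while $\int u(x,x)\,dx\lesssim\cU$ by Proposition~\ref{p:har}. Thus \eqref{e:wick} implies \eqref{e:dt}.

The bound \eqref{e:dt} also holds for the shifted masses, and $\vartheta$ is much larger than $\ell^Cr^\alpha$. Hence $t\mapsto G^t_{-t\vartheta}(a,b)$ is increasing and $t\mapsto G^t_{+t\vartheta}(a,b)$ is decreasing. This shows that $G^1_{+\vartheta}(a,b)\le G(a,b)\le G^1_{-\vartheta}(a,b)$.

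\emph{Step 2: from $a,b$ to $a^*,b^*$.} Let $t=1$, $q\in\X$ and $|x-q|\ge\sqrt r$. By \eqref{e:Z} and \eqref{e:ibp},
\[
\av{Z\phi_q}=\zeta_q-\sum_p\zeta_p\av{\phi_q\partial_p\mathcal V}.
\]
By Lebowitz's inequality and \eqref{e:harG}, $|\av{\phi_q\partial_p\mathcal V}|\lesssim\bar\mu_pe^{R|x-p|}G^1(x,q)$. Also $|\zeta_q|\lesssim r^{\alpha/2}e^{-2R|x-q|}\lesssim r^{\alpha/2}G^1(x,q)$. Therefore $|\av{Z\phi_q}|\lesssim r^{\alpha/2}G^1(x,q)$. Applying this with $(x,q)=(a,b)$ and then with $(x,q)=(b,a^*)$, we find
\[
|G^*(a,b)/G^1(a,b)-1|\lesssim r^{\alpha/2}.
\]
On the other hand, \eqref{e:har} with $q=a$ gives $G^1(a,b)\lesssim\cU$. Lowering the mass by $\vartheta$ thus multiplies $G^1(a,b)$ by at least $\exp(\vartheta\ell^{-C})$, which absorbs the error.
\end{proof}

In the sparse model the field on $\V$ can be integrated out. The marginal on $S^*$ is a ferromagnet with Hamiltonian $\frac12\phi\cdot K\phi+\int U_x(\phi_{x^*})\,dx$, where
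\begin{equation}\label{e:schur}
K=(\bG|_{S^*\times S^*})^{-1},\qquad K(s,s')=\frac{\one_{s=s'}}{\varrho_s}-\frac{\tilde g(s,s')}{\varrho_s\varrho_{s'}}.
\end{equation}
Here $\tilde g\ge0$ is the Green's function on $\V$ of the form $\tilde\cE(f)=\cE(f)+\int f^2+\sum_sf(s)^2/\varrho_s$.

\begin{lemma}\label{l:ct}
One has $\tilde g(x,y)\le C\delta^{-2}e^{-|x-y|/\sqrt r}$.
\end{lemma}

\begin{proof}
The effective resistance between two points of a lattice box of side $r/\delta$ is at most $C\ell$. Comparing $f$ on $B_s$ with $f(s)$ and summing over $s$ gives $\int f^2\le Cr^2\ell\,\tilde\cE(f)$. We now use the Combes--Thomas argument. For $y\in\V$, let $\psi=|\cdot-y|/\sqrt r$ and $f=e^\psi\tilde g(\cdot,y)$. Along each edge $\psi$ changes by at most $C\delta/\sqrt r$, so that
\[
f(y)=\tilde\cE(e^{-\psi}f,e^\psi f)\ge\tilde\cE(f)-\frac Cr\int f^2\ge\int f^2 .
\]
Since $\max f\le\delta^{-1}\|f\|_{L^2}$, we conclude that $\max f\le\delta^{-2}$.
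\end{proof}

\subsection{Models which are close everywhere}

\begin{proof}[Proof of Theorem~\ref{t:comp}, Item 1]
Let $\sigma=1+\max_x\max\{\Gamma(x,x),\Gamma'(x,x)\}$. Choose $\varrho_s=\sigma-\Gamma(s,s)$ for $\cM$ and $\varrho'_s=\sigma-\Gamma'(s,s)$ for $\cM'$. The matrices $\bG$ and $\bG'$ then have the same diagonal on $S^*$, so both sparse models have the Wick constant $\sigma$.

Let $s\ne s'$. Average both points over balls of radius $h=\eta^{1/3}$ and use \eqref{e:g2}. This gives
\[
|\Gamma-\Gamma'|(s,s')\lesssim(h/r)^\alpha+\eta h^{-2}\lesssim r^{19}.
\]
Taking the geometric mean with \eqref{e:g1} and summing over $s'$, we see that the restriction of $\bG-\bG'$ to $S^*$ has norm at most $r^6$ on $\ell^2(S^*)$. As $\varrho,\varrho'\ge1$, the matrices $K$ and $K'$ have norm at most $1$. Hence every entry of $K-K'=K(\bG'-\bG)K'$ is at most $r^6$ in absolute value. We use this bound for $|s-s'|\le r^{1/4}$, and \eqref{e:schur} with Lemma~\ref{l:ct} for larger distances. Since $\delta,\delta'\ge\eta^N$, we obtain
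\begin{equation}\label{e:KK}
\sum_{s'}|K-K'|(s,s')\,e^{R|s-s'|}\le r^3 .
\end{equation}

Set $\cJ_{s^*s'^*}=|K-K'|(s,s')$ for $s\ne s'$. Add the couplings $\cJ$ to the sparse model of $\cM'$ and lower its mass by $2r$. The result is an extended model. Its marginal on $S^*$ has larger couplings than the marginal of the sparse model of $\cM$. It also has smaller diagonal quadratic terms, by \eqref{e:KK} and because $|\int_{B_s}(m-m')|\le\eta\le r^3$. By Griffiths' inequality, its two-point function dominates $G^*$.

Now replace $\cJ$ by $\tau\cJ$ with $\tau\in[0,1]$. By Proposition~\ref{p:har} and \eqref{e:KK},
\[
\partial_\tau\av{\phi_{a^*}\phi_{b^*}}=\frac12\sum_{s,s'}\cJ_{s^*s'^*}u(s^*,s'^*)\lesssim r^3\sum_sW(s)\lesssim r\,\cU .
\]
So $\cJ$ can be removed if the mass is lowered at the same time by $\sqrt r$. Altogether $G^*\le G'^*_{-\vartheta}$. Applying Proposition~\ref{p:sparse} to both models gives $G(a,b)\le G'_{-5\vartheta}(a,b)$ for $|a-b|\ge2\sqrt r$. This proves the claim with $\kappa=\alpha^2/300$.
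\end{proof}

\subsection{Rare modifications}

We now take $\varrho\equiv1$, fix $a,b$, and put $\rho=N\ell^2$. We first make the Wick constant local. Let $\Gamma^{\rm loc}(s,s)$ be the value of $\Gamma(s,s)$ when all conductances at distance more than $\ell^2$ from $s$ are replaced by $1$. By the maximum principle and \eqref{e:g1}, the two values differ by at most $C\ell e^{-c\ell^2}$.

Let $\mathcal S(\cM)$ be the sparse model of $\cM$, with $\Gamma^{\rm loc}(s,s)+1$ as the Wick constant at $s^*$. Let $\cG(\cM)=\av{\phi_{a^*}\phi_{b^*}}$ in this model. In what follows, $\D$ refers to $\phi_{a^*}\phi_{b^*}$. For a unit square $\square$, define
\[
d_s=\dist(s,\square),\qquad\varphi_s=e^{-4R(d_s-4\rho)_+},\qquad X=\sum_s\varphi_s\phi_{s^*},\qquad Y_\square(\cM)=\D(X^2),
\]
the last quantity being computed in $\mathcal S(\cM)$.

\begin{lemma}\label{l:fe}
One has $\sum_\square Y_\square(\cM)\le e^{1/r}\cU$. If $\cM$ and $\cM'$ agree outside the $2\rho$-neighbourhood of $\square$, then
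\begin{equation}\label{e:fe}
|\cG(\cM')-\cG(\cM)|+Y_\square(\cM')\le e^{r^{-5}}Y_\square(\cM).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:har}, $Y_\square\lesssim\sum_{s,s'}\varphi_s\varphi_{s'}e^{R(d_s+d_{s'}+2)}W(s)$. Summing over $s'$ and $\square$, and then over $s$ using \eqref{e:W}, gives $\sum_\square Y_\square\lesssim r^{-4}e^{10R\rho}\cU$. Since $R\rho\lesssim1$, the first claim follows.

Join $\mathcal S(\cM)$ to $\mathcal S(\cM')$ by interpolating the conductances and the coefficients $w_p$ linearly. All models on this path are extended models. The derivative of the Hamiltonian of the marginal on $S^*$ is a quadratic form $\frac12\phi\cdot Q\phi$, and we claim that
\begin{equation}\label{e:Q}
|Q(s,s')|\le C\varphi_s\varphi_{s'}.
\end{equation}
The contribution of $w$ is diagonal, is at most $2r^2\ell^3$, and vanishes unless $d_s\le4\rho$. By \eqref{e:schur}, the contribution of the conductances is $\dot\cE(\tilde g(\cdot,s),\tilde g(\cdot,s'))$. By Cauchy--Schwarz, it suffices to show that the energy of $\tilde g(\cdot,s)$ on the modified edges is at most $C\varphi_s^2$. For $d_s\le4\rho$ this holds because $\tilde\cE(\tilde g(\cdot,s))=\tilde g(s,s)\le1$. For $d_s>4\rho$, Lemma~\ref{l:ct} bounds the square root of that energy by $C\rho\delta^{-3}e^{-(d_s-3\rho)/\sqrt r}\le\varphi_s$. This proves \eqref{e:Q}.

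Since $\D$ is non-negative on monomials, \eqref{e:Q} gives $|\dot\cG|\le CY_\square$ along the path. Moreover,
\[
\dot Y_\square=-\frac12\sum_{s,s'}Q(s,s')\Big(\D(X^2\phi_{s^*}\phi_{s'^*})-\av{X^2}\D(\phi_{s^*}\phi_{s'^*})-\av{\phi_{s^*}\phi_{s'^*}}\D(X^2)\Big).
\]
By \eqref{e:Q} and \eqref{e:m2}, it follows that
\[
|\dot Y_\square|\le C\big(\D(X^4)+2\av{X^2}\D(X^2)\big)\le C\av{X^2}Y_\square .
\]
Lemma~\ref{l:var} gives $\av{X^2}\lesssim r^{-4}$, and Gronwall's inequality yields \eqref{e:fe}.
\end{proof}

The factor in \eqref{e:fe} is large, but it depends on the sparse scale $r$ and not on the lattice spacing. This is why the probability of a defect can compensate for it.

\begin{proof}[Proof of Theorem~\ref{t:comp}, Item 2]
For $\tau\in[0,1]$, let $\cM^\tau$ equal $\cM'$ on each unit square with probability $\tau$, and $\cM$ otherwise. These choices are independent of each other and of $(\cM,\cM')$. Then
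\[
\partial_\tau\E\,\cG(\cM^\tau)=\sum_\square\E\,\Delta_\square,
\]
where $\Delta_\square$ is the change in $\cG(\cM^\tau)$ when the model on $\square$ is switched from $\cM_\square$ to $\cM'_\square$. It vanishes outside the event $E_\square=\{\cM_\square\ne\cM'_\square\}$.

Obtain $\cM^\circ$ from $\cM^\tau$ by putting conductances $1$ and mass $0$ on all squares within distance $\rho$ of $\square$. By assumption, $\cM^\circ$ is independent of $E_\square$. We apply \eqref{e:fe} to pass to $\cM^\circ$, use this independence, and apply \eqref{e:fe} again to return:
\[
\E|\Delta_\square|\le2e^{r^{-5}}\,\PP(E_\square)\,\E\,Y_\square(\cM^\circ)\le2e^{2r^{-5}-1/\eta}\,\E\,Y_\square(\cM^\tau).
\]
Now sum over $\square$ using Lemma~\ref{l:fe}. Since $r^{-5}\le32\eta^{-1/12}$, we obtain
\[
|\partial_\tau\E\,\cG(\cM^\tau)|\le\frac r2\,\E\,\cU .
\]
The same bound holds for shifted masses. Hence $\tau\mapsto\E\,\cG_{-\tau r}(\cM^\tau)$ is non-decreasing, and $\E\,\cG(\cM)\le\E\,\cG_{-r}(\cM')$. Replacing $\Gamma^{\rm loc}$ by $\Gamma$ changes the mass by less than $r$. Proposition~\ref{p:sparse}, applied to each realisation of $\cM$ and $\cM'$, then gives $\E\,G(a,b)\le\E\,G'_{-5\vartheta}(a,b)$ for $|a-b|\ge2\sqrt r$.
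\end{proof}

\section{Proof of the main results}\label{s:proof}

We first remove the ultraviolet cutoff, uniformly in the volume.

\begin{prop}\label{p:cont}
There is $\kappa>0$ such that the following holds for small $\eps$. Let $A$ be $\eps$-regular, let $|m|\le C\ell_\eps^2$, and let $G$ be the two-point function of the discretisation of $(A,m)$ with spacing $\eps^2$. Then $G_{+\eps^\kappa}\le G[A,m]\le G_{-\eps^\kappa}$ on $\{|x-y|\ge\eps^\kappa\}$.
\end{prop}

\begin{proof}
By Lemma~\ref{l:disc}, the discretisations with spacings $\eps^22^{-k}$ and $\eps^22^{-k-1}$ are at distance at most $\eta_k=C(\eps2^{-k})^\theta$. Item~1 of Theorem~\ref{t:comp} applies to them, with an $N$ that does not depend on $k$. The resulting mass shifts sum to at most a positive power of $\eps$. Chain these comparisons and let $k\to\infty$ using Lemma~\ref{l:nelson}.
\end{proof}

The same argument with a smaller $\eps$ shows that $G[A,m]$ is locally bounded off the diagonal. It is non-negative and decreasing in $m$ because its lattice approximations are.

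\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\tilde V$ and $\beta$ be as in Lemma~\ref{l:V}. Set $\hat V=\tilde V$ on the unit squares where $\sup_{B\subset\square}|\int_B\tilde V|\le\eps^\beta$, and $\hat V=0$ on the others. Let $\cM^1,\cM^2,\cM^3$ be the discretisations with spacing $\eps^2$ of
\[
(A_\eps,m+\tilde V),\qquad(\hat A,m+\hat V),\qquad(\bar A,m).
\]
Take $\eta=\eps^{\beta'}$ with $\beta'>0$ small, and take $N$ large. Each of the following four comparisons costs a mass shift of at most a positive power of $\eps$, and holds at all distances above such a power.
\begin{enumerate}
\item For each realisation, $G^\eps_m$ compares with $\cM^1$, by Proposition~\ref{p:cont} and since $|V_\eps-\tilde V|\le\eps$.
\item The pair $(\cM^1_\square,\cM^2_\square)$ depends only on $A$ within distance $\ell_\eps^2$ of $\square$. Its two members differ with probability at most $e^{-1/\eta}$, by Theorem~\ref{t:akm} and Lemma~\ref{l:V}. So $\cM^1$ compares with $\cM^2$ in expectation, by Item~2 of Theorem~\ref{t:comp}.
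\item For each realisation, $d(\cM^2,\cM^3)\le\eta$ by Lemma~\ref{l:disc}, Proposition~\ref{p:hom} and the definition of $\hat V$. So $\cM^2$ compares with $\cM^3$, by Item~1 of Theorem~\ref{t:comp}.
\item The model $\cM^3$ compares with $\bar G_m$, by Proposition~\ref{p:cont}.
\end{enumerate}
Chaining these comparisons and decreasing $\kappa$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
The statement about $\E\,G^\eps_m$ follows from the one about $\bar G_m$, from Theorem~\ref{t:main} and from monotonicity in $m$. It remains to treat $\bar G_m$.

\emph{Existence of a threshold.} The discretisation of $(\bar A,m)$ with spacing $\delta=\eps^2$ is a translation invariant $\phi^4$ model with couplings of finite range. Its Wick constant converges as $L\to\infty$. We replace it by its limit, which changes $m$ by $o(1)$ and does not affect the strict inequalities below. Multiply the pair couplings by a parameter $\beta$, keeping the single-site measure fixed. Let $\beta_c(m)$ be the threshold for spontaneous magnetisation, which is non-decreasing in $m$. We use two known results.
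\begin{itemize}
\item For $\beta<\beta_c$ the susceptibility is finite \cite{ABF87}. The Simon--Lieb inequality \cite{FFS92} then gives exponential decay on all large tori, so the model is disordered.
\item The infinite-volume free state is the symmetric mixture of the plus and minus states \cite[Thm~1.1]{GPPS}. For $\beta>\beta_c$ its two-point function is therefore at least the square of the spontaneous magnetisation. A torus dominates any free box inside it by Griffiths' inequality, so the model is ordered.
\end{itemize}
Let $m_\delta=\inf\{m:\beta_c(m)>1\}$. Then $m_\delta\le C\ell_\eps$, since for larger $m$ the two-point function is dominated by that of a massive Gaussian field. For $m>m_\delta$ the model with $\beta=1$ is disordered. For $m<m_\delta$ the model with $\beta=1+\delta^3$ is ordered, and this is a lattice model at distance $O(\delta)$ from the one with $\beta=1$.

By Theorem~\ref{t:comp} and Proposition~\ref{p:cont}, there is $\kappa>0$ such that for $|m|\le\ell_\eps^2$ the function $\bar G_m$ is disordered if $m>m_\delta+\eps^\kappa$ and ordered if $m<m_\delta-\eps^\kappa$. Given $m<m'$, take $\eps$ small to conclude that $\bar G_m$ is ordered or $\bar G_{m'}$ is disordered. Hence there is a threshold $m_c(\bar A,\lambda)\in[-\infty,\infty)$, with disorder above it and order below it.

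Two further properties follow from this argument. First, $m_c$ is continuous in $\bar A$, because the discretisations of two matrices at distance $\eps$ are at distance $O(\eps^\theta)$. Second, all the estimates used hold equally on the tori $\R^2/L\mathcal Z$ for a fixed subgroup $\mathcal Z\subset\Z^2$ of finite index. As $m_\delta$ does not depend on $\mathcal Z$, neither does $m_c$.

\emph{The value of the threshold.} Set $\mathfrak m=m_c(\mathrm{Id},1)$. The standard $\phi^4_2$ model has long range order for sufficiently negative $m$ by \cite{GJS75}, see also \cite[Sec.~1]{BD24} for the formulation on tori. Thus $\mathfrak m$ is finite.

Suppose that $\bar A=\bar\lambda\,T^{-1}T^{-\top}$ for a rational matrix $T$, and substitute $\phi(x)=(\det\bar A)^{-1/4}\psi(Tx)$. The field $\psi$ lives on $\R^2/LT\Z^2$. It has coefficient matrix $\mathrm{Id}$, coupling $1$ and mass $m/\bar\lambda$, and it is Wick ordered relative to $(\bar\lambda^{-1}-\Delta)^{-1}$. Passing to Wick ordering relative to $(1-\Delta)^{-1}$ changes its mass to
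\[
\frac m{\bar\lambda}-\frac3{4\pi}\log\bar\lambda+o(1),\qquad L\to\infty.
\]
Letting $L$ run through the multiples of a common denominator of the entries of $T$, we obtain \eqref{e:mc} for such $\bar A$. These matrices are dense, since $\bar A\mapsto\bar A/\bar\lambda$ is a homeomorphism of the positive definite cone. The general case follows by continuity.
\end{proof}

\appendix
\section{Lattice approximation in finite volume}\label{a:lat}

The following is Nelson's argument \cite{Sim74}, adapted to variable coefficients. Constants here may depend on $L$, $\eps$ and $m$.

\begin{lemma}\label{l:nelson}
Let $A$ be $\eps$-regular and let $m$ be bounded. Then \eqref{e:nu} defines a probability measure, and the two-point functions of the discretisations with spacing $\delta_k=\eps^22^{-k}$ converge to $G[A,m]$ as distributions.
\end{lemma}

\begin{proof}
Let $T_k=(\Gamma^{\delta_k})^{1/2}$ and $T_\infty=\Gamma^{1/2}$. Realise all the Gaussian fields as $T_k\xi$ for one spatial white noise $\xi$. By Lemma~\ref{l:disc},
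\[
\|T_k-T_\infty\|\le\|\Gamma^{\delta_k}-\Gamma\|^{1/2}\le C2^{-k\theta/2}.
\]
By ellipticity, the $n$th eigenvalue of $T_k$ is at most $Cn^{-1/2}$, so the $T_k$ are bounded in the Schatten class of order $3$. By interpolation they converge geometrically in the class of order $4$. Hence the cross-covariances $T_jT_k$ converge to $\Gamma$ in $L^2(\T\times\T)$, geometrically in $j\wedge k$.

The heat kernel bounds give $\sup_{k,x}\|T_k(x,\cdot)\|_{L^q}<\infty$ for $q<2$. By Young's inequality, the kernels $T_jT_k$ are bounded in every $L^p$ with $p<\infty$, so they also converge geometrically in $L^4$. By Wick's theorem, the interactions $\mathcal V_k$ in \eqref{e:nu} therefore satisfy $\|\mathcal V_j-\mathcal V_k\|_{L^2(\PP)}\le Ce^{-ck}$ for $k\le j\le\infty$.

By \eqref{e:g1} we have $\mathcal V_k\ge-Ck^2$ for $k\ge1$. Hypercontractivity now gives $\PP(\mathcal V_j<-Ck^2-1)\le C\exp(-ce^{ck})$ for all $j$ and $k$. Thus $e^{-\mathcal V_j}$ is bounded in every $L^p(\PP)$, and the claim follows by uniform integrability.
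\end{proof}

\begin{thebibliography}{ACCN87}
\small
\bibitem[ABF87]{ABF87} M.~Aizenman, D.~Barsky, R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47 (1987).
\bibitem[ACCN87]{ACCN87} M.~Aizenman, J.~Chayes, L.~Chayes, C.~Newman. The phase boundary in dilute and random Ising and Potts ferromagnets. \emph{J. Phys. A} 20 (1987).
\bibitem[AG91]{AG91} M.~Aizenman, G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.} 63 (1991).
\bibitem[AKM19]{AKM19} S.~Armstrong, T.~Kuusi, J.-C.~Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.
\bibitem[Aro67]{Aro67} D.~Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73 (1967).
\bibitem[BD24]{BD24} R.~Bauerschmidt, B.~Dagallier. Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures. \emph{Comm. Pure Appl. Math.} 77 (2024).
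\bibitem[CFX24]{CFX24} Y.~Chen, B.~Fehrman, W.~Xu. Periodic homogenisation for two dimensional generalised parabolic Anderson model. arXiv:2401.05718.
\bibitem[CJN23]{CJN23} F.~Camia, J.~Jiang, C.~Newman. Monotonicity of Ursell functions in the Ising model. \emph{Comm. Math. Phys.} 401 (2023).
\bibitem[CJN26]{CJN26} F.~Camia, J.~Jiang, C.~Newman. Erratum to: Monotonicity of Ursell functions in the Ising model. arXiv:2611.09151.
\bibitem[CS25]{CS25} N.~Clozeau, H.~Singh. Renormalisation of singular SPDEs with correlated coefficients. arXiv:2507.23737.
\bibitem[CX23]{CX23} Y.~Chen, W.~Xu. Periodic homogenisation for $P(\phi)_2$. arXiv:2311.16398.
\bibitem[CX24]{CX24} Y.~Chen, W.~Xu. Operator dependent para-controlled calculus, periodic homogenisation and singular PDEs. arXiv:2404.16320.
\bibitem[DD03]{DD03} G.~Da Prato, A.~Debussche. Strong solutions to the stochastic quantization equations. \emph{Ann. Probab.} 31 (2003).
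\bibitem[Del99]{Del99} T.~Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoam.} 15 (1999).
\bibitem[FFS92]{FFS92} R.~Fern\'andez, J.~Fr\"ohlich, A.~Sokal. \emph{Random Walks, Critical Phenomena, and Triviality in Quantum Field Theory}. Springer, 1992.
\bibitem[GJS75]{GJS75} J.~Glimm, A.~Jaffe, T.~Spencer. Phase transitions for $\phi^4_2$ quantum fields. \emph{Comm. Math. Phys.} 45 (1975).
\bibitem[GPPS22]{GPPS} T.~Gunaratnam, C.~Panagiotis, R.~Panis, F.~Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. arXiv:2211.00319.
\bibitem[Gri06]{Gri06} G.~Grimmett. \emph{The Random-Cluster Model}. Springer, 2006.
\bibitem[HS23]{HS23} M.~Hairer, H.~Singh. Periodic space-time homogenisation of the $\phi^4_2$ equation. arXiv preprint, November 2023.
\bibitem[HS25]{HS25} M.~Hairer, H.~Singh. Homogenisation of singular SPDEs. arXiv:2510.19339.
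\bibitem[MW53]{MW53} T.~Motzkin, W.~Wasow. On the approximation of linear elliptic differential equations by difference equations with positive coefficients. \emph{J. Math. and Phys.} 31 (1953).
\bibitem[SG73]{SG73} B.~Simon, R.~Griffiths. The $(\phi^4)_2$ field theory as a classical Ising model. \emph{Comm. Math. Phys.} 33 (1973).
\bibitem[Sim74]{Sim74} B.~Simon. \emph{The $P(\phi)_2$ Euclidean (Quantum) Field Theory}. Princeton University Press, 1974.
\end{thebibliography}

\end{document}
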